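\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathcal R}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\title[Convergence of Fourier series in a fixed order]
{Convergence of Fourier series in a fixed order\\
on every compact abelian group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
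The characters of every infinite compact metrizable abelian group can
be arranged in a sequence for which the Carleson--Hunt maximal
inequality holds for all \(1<p<\infty\), with constants depending on
\(p\) alone. In this order the characters form a Schauder basis of
\(L^p\), and the Fourier series of every \(L^p\) function converges
almost everywhere. The result gives dimension-free bounds on
\(\T^d\), and it covers the infinite-dimensional torus, where summation
over finite sign-symmetric sets always fails in \(L^p\) for \(p\ne2\).
It also shows that Kolmogorov's rearrangement problem and Garsia's
conjecture have affirmative answers for all systems of characters.
The estimates are first proved for a well-ordering of the dual group,
which is in general transfinite. A descent through this well-ordering,
with one step at each Littlewood--Paley scale, then replaces its
infinite initial segments by finite sets.
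\end{abstract}

\maketitle

\section*{Introduction}
The dual of a compact abelian group carries no preferred order, so the
summation of a Fourier series begins with a choice. One possibility is
to let the function decide, and to take the largest coefficients first.
K\"orner \cite{K96} showed that this can produce almost-everywhere
divergence on the circle. Nielsen \cite{N26} recently proved that it
does so for a generic continuous function on every infinite compact
abelian group. The other possibility is to fix an order in advance.
For the trigonometric system the usual order gives convergence in norm
and almost everywhere for all \(f\in L^p\), \(1<p<\infty\), by the
theorems of M.~Riesz, Carleson \cite{C66} and Hunt \cite{H68}. The
Paley order does the same for the Walsh system \cite{B67,S69}.

Since the failure of the decreasing order is shared by all character
systems, one may ask whether the existence of a good fixed order is
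shared as well. For general orthonormal systems and \(p=2\), this is
Kolmogorov's rearrangement problem, whose finite form is Garsia's
conjecture \cite{Ga70}. Lewko \cite{L26} has disproved both, even for
systems of unimodular functions. We show that characters behave
differently. The dual of every infinite compact metrizable abelian
group has one enumeration whose maximal partial-sum operator is
bounded on every \(L^p\), \(1<p<\infty\), with bounds that do not depend
on the group. For nonmetrizable groups the same holds for each
countable set of characters.

The central difficulty is already visible on the infinite-dimensional
torus \(\T^\infty\). For \(p\ne2\) it is not clear that the dual can be
exhausted by \emph{any} finite sets whose Fourier projections are
uniformly bounded on \(L^p\). Boxes, balls, hyperbolic crosses and all
their weighted variants have norms that grow exponentially with the
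dimension (Proposition~\ref{prop:symmetric}). Our principal new tool is
a construction of such finite sets. We start from a well-ordering of
the dual whose initial segments are good multipliers but are usually
infinite. At each Littlewood--Paley scale we pass to a smaller initial
segment, in such a way that the change is invisible where consecutive
scales overlap. A well-ordered set has no infinite descending
sequence, so the process stops and leaves a finite set. The number of
steps does not enter the estimates.

The closest earlier results concern particular groups or one-sided
spectra. On \(\T^d\), Fefferman \cite{F71} obtained almost-everywhere
convergence of polygonal sums, by a method whose constants depend on
the dimension. For totally disconnected groups, Young \cite{Y76} and
Schipp \cite{Sc76} proved that Vilenkin systems are bases of \(L^p\);
Chen and Hong \cite{CH26} have extended this to vector-valued
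functions. Gosselin \cite{G73} proved almost-everywhere convergence for
Vilenkin systems of bounded type. For totally disconnected groups the
difficulty just described is absent, because the dual is a union of
finite subgroups. On \(\T^\infty\), Hedenmalm and Saksman \cite{HS03}
proved a Carleson theorem for the Hardy space \(H^2\), and Aleman,
Olsen and Saksman \cite{AOS14} showed that the monomials are a basis
of \(H^p\); see also the survey \cite{DS19}. These results use
half-spaces which meet the positive cone in finite sets, and this is
not possible for the whole dual. We are not aware of an earlier proof
that the characters form a basis of \(L^p(\T^\infty)\) in some order
for any \(p\ne2\). For \(N\) uniformly bounded orthonormal functions,
Bourgain \cite{Bo89} found an order with \(L^2\) maximal constant
\(O(\log\log N)\), which is optimal in that generality \cite{L26}.
Garsia \cite[pp.~79--81]{Ga70} explained how to pass from finite to
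infinite systems in \(L^2\), where all the projections involved are
contractions.

Section~\ref{sec:statement} contains the main theorem and the
obstruction for symmetric sets. Section~\ref{sec:descent} converts a
suitable well-ordering into an enumeration.
Section~\ref{sec:towers} introduces a lexicographic well-ordering and
proves a square-function estimate for it, and
Section~\ref{sec:maximal} proves its maximal inequality.
Section~\ref{sec:end} completes the proof and derives the
consequences. Standard facts on duality and Haar measure can be found
in \cite{Rudin}.

\section{Statement and notation}\label{sec:statement}

Until Corollary~\ref{cor:subset}, \(G\) denotes an infinite compact
metrizable abelian group with Haar probability measure \(\mu\). We
write \(G\) additively and its countable dual \(\Gamma\)
multiplicatively. Functions are complex-valued, and
\(\widehat f(\gamma)=\int f\overline\gamma\,d\mu\). The \emph{spectrum}
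of \(f\) is the set where \(\widehat f\ne0\), and a \emph{polynomial} is
a function with finite spectrum. For \(A\subseteq\Gamma\), let \(P_A\) be
the orthogonal projection of \(L^2(G)\) onto the functions with spectrum
in \(A\). The constants implicit in \(\lesssim\) and \(\asymp\) depend only
on the exponents in use, and never on the group.

\begin{theorem}\label{thm:main}
There are constants \(C_p\), \(1<p<\infty\), with the following property.
The dual of every infinite compact metrizable abelian group \(G\) has
an enumeration \((\gamma_n)_{n\geq1}\) such that
\begin{equation}\label{eq:main}
 \Bigl\|\sup_{N\geq1}\Bigl|\sum_{n=1}^N
      \widehat f(\gamma_n)\gamma_n\Bigr|\Bigr\|_p
 \leq C_p\|f\|_p
\end{equation}
for all \(1<p<\infty\) and all \(f\in L^p(G)\). The series
\(\sum_n\widehat f(\gamma_n)\gamma_n\) converges to \(f\) almost
everywhere and in norm, and \((\gamma_n)\) is a Schauder basis of
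\(L^p(G)\).
\end{theorem}

Before turning to the proof, we show that the familiar summation
domains cannot give such a result. Call a set of integer vectors
\emph{sign-symmetric} if it is invariant under changing the sign of
any one coordinate.

\begin{proposition}\label{prop:symmetric}
Let \(1<p<\infty\), \(p\ne2\). There is \(b_p>1\) such that
\[
 \|P_K\|_{L^p(\T^d)\to L^p(\T^d)}\geq b_p^{\,d}
\]
whenever \(K\subseteq\Z^d\) is finite, sign-symmetric, and contains a
point with no zero coordinate. Hence, if finite sign-symmetric sets
\(K_N\) increase to the dual of \(\T^\infty\), then \(P_{K_N}f\) is
unbounded in norm for some \(f\in L^p(\T^\infty)\). If \(p<2\), there is
also an \(f\in L^p(\T^\infty)\) for which \(P_{K_N}f\) diverges on a set
of positive measure.
\end{proposition}

\begin{proof}
Put \(I_p=\|\cos\theta\|_p^p\), so that
\(I_{p+2}=\frac{p+1}{p+2}I_p\). The derivative of
\(\|\cos\theta+t\cos3\theta\|_p^p\) at \(t=0\) is
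\[
 p(4I_{p+2}-3I_p)=\frac{p(p-2)}{p+2}I_p\ne0.
\]
We can therefore fix \(u(\theta)=\cos\theta+t\cos3\theta\) with
\(b_p:=\|\cos\theta\|_p/\|u\|_p>1\).

Among the points of \(K\) with no zero coordinate, choose \(n\) with
\(\sum_i|n_i|\) maximal, and let \(f=\prod_iu(n_i\theta_i)\). Its
frequencies are the points \((a_in_i)_i\) with \(a_i\in\{\pm1,\pm3\}\).
By symmetry and maximality, such a point lies in \(K\) exactly when all
\(|a_i|=1\). Thus \(P_Kf=\prod_i\cos(n_i\theta_i)\) and
\(\|P_Kf\|_p=b_p^{\,d}\|f\|_p\).

For each \(d\), this applies to \(K_N\cap\Z^d\) when \(N\) is large, so
the norms of \(P_{K_N}\) tend to infinity. The uniform boundedness
principle gives the second assertion. If \(p<2\) and \(P_{K_N}f\)
converged almost everywhere for every \(f\in L^p\), then Stein's maximal
principle \cite{St61} would give a uniform weak \((p,p)\) bound.
Interpolation with \(L^2\) would give uniform bounds at the exponents
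between \(p\) and \(2\), which we have just excluded.
\end{proof}

\section{The passage from a well-ordering to a sequence}
\label{sec:descent}

\subsection{Admissible well-orderings}

Let \(\prec\) be a well-ordering of \(\Gamma\). An \emph{initial segment}
is a set containing all predecessors of each of its elements; this
includes \(\varnothing\) and \(\Gamma\). For a polynomial \(f\), put
\[
 \M f=\sup\{|P_Lf|:L\text{ is an initial segment}\}.
\]

\begin{definition}
The well-ordering is \emph{admissible}, with constants
\((A_p)_{1<p<\infty}\), if
\begin{align}
 \Bigl\|\Bigl(\sum_i|P_{L_i}f_i|^2\Bigr)^{1/2}\Bigr\|_p
 &\leq A_p\Bigl\|\Bigl(\sum_i|f_i|^2\Bigr)^{1/2}\Bigr\|_p,
 \label{eq:square}\\
 \|\M f\|_p&\leq A_p\|f\|_p\label{eq:maximal}
\end{align}
for all \(1<p<\infty\), all polynomials \(f\), and all finite families of
polynomials \(f_i\) and initial segments \(L_i\).
\end{definition}

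Taking the segment \(\Gamma\) shows that \(A_p\geq1\). No restriction is
placed on the order type. The aim of this section is to show that it
can always be reduced to that of the positive integers.

\begin{theorem}\label{thm:convert}
If \(\Gamma\) has an admissible well-ordering with constants \(A_p\), then
it has an enumeration for which \eqref{eq:main} holds for all
polynomials and all \(1<p<\infty\), with \(C_p\lesssim A_p\).
\end{theorem}

\subsection{A Littlewood--Paley decomposition with finite spectra}

We first construct smooth cutoffs whose bounds are independent of the
group. They are represented as conditional expectations of a
martingale, a device due to Rota \cite{R62} and used in
Littlewood--Paley theory by Stein \cite{St70}.

\begin{lemma}\label{lem:LP}
There are finite sets \(\varnothing=Q_0\subseteq Q_1\subseteq\cdots\) with
union \(\Gamma\) and functions \(\varphi_j:\Gamma\to[0,1]\), \(j\geq0\),
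such that \(\varphi_j=1\) on \(Q_j\), \(\varphi_j=0\) outside \(Q_{j+1}\),
and the following holds. Let \(\Phi_j\) be the Fourier multiplier with
symbol \(\varphi_j\), let \(\Phi_j=0\) for \(j<0\), and put
\(\Delta_j=\Phi_j-\Phi_{j-1}\). Then, for \(1<p<\infty\) and every
polynomial \(f\),
\begin{equation}\label{eq:LP}
 \Bigl\|\sup_j|\Phi_jf|\Bigr\|_p+
 \Bigl\|\Bigl(\sum_j|\Delta_jf|^2\Bigr)^{1/2}\Bigr\|_p
 \lesssim\|f\|_p.
\end{equation}
\end{lemma}

\begin{proof}
For a nonempty finite \(F\subseteq\Gamma\), the probability measure
\(\nu_F=|F|^{-1}|\sum_{\eta\in F}\eta|^2\mu\) satisfies
\[
 \kappa_F(\gamma):=\int\gamma\,d\nu_F=\frac{|F\cap\gamma F|}{|F|}.
\]
This function is finitely supported and takes values in \([0,1]\).
Suppose \(Q_j\) has been chosen. It generates a group isomorphic to
\(\Z^d\times H\) with \(H\) finite. Taking for \(F\) the product of a large
cube with \(H\), we obtain \(\nu_j=\nu_F\) and \(\kappa_j=\kappa_F\) with
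\[
 \sum_{\gamma\in Q_j}(1-\kappa_j(\gamma))\leq2^{-j}.
\]
Let \(Q_{j+1}\) be any finite set containing \(Q_j\), the support of
\(\kappa_j\), and the first \(j\) elements of a fixed list of \(\Gamma\).

Put \(\psi_j=\prod_{i\geq j}\kappa_i^2\), and let \(\Psi_j\) be the
corresponding multiplier, with \(\Psi_{-1}=0\). Define \(\varphi_j\) to be
\(1\) on \(Q_j\) and \(\psi_j\) elsewhere. Then
\[
 \sum_\gamma|\varphi_j(\gamma)-\psi_j(\gamma)|
 \leq2\sum_{i\geq j}\sum_{\gamma\in Q_j}(1-\kappa_i(\gamma))
 \leq2^{2-j},
\]
so \(|\Phi_jf-\Psi_jf|\leq2^{2-j}\|f\|_1\) everywhere. It is thus enough
to prove \eqref{eq:LP} with \(\Psi_j\) in place of \(\Phi_j\).

Let \(Y,X_0,X_1,\ldots\) be independent random elements of \(G\) with laws
\(\mu,\nu_0,\nu_1,\ldots\). If \(\gamma\in Q_i\), then
\(\E|1-\gamma(X_i)|^2\leq2^{1-i}\). Hence, almost surely, all the products
\(\prod_i\gamma(X_i)\) converge. Since \(G\) is compact and characters
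separate points, the series \(Z_j=\sum_{i\geq j}X_i\) converge in \(G\)
almost surely. The \(\sigma\)-algebras
\[
 \mathcal G_j=\sigma(Y+Z_j,\,X_0,\ldots,X_{j-1})
\]
increase with \(j\). The element \(Y+Z_j\) has law \(\mu\) and is
independent of the whole sequence \((X_i)\), so \(Z_j\) is independent of
\(\mathcal G_j\). Consequently
\[
 \E(\gamma(Y)\mid\mathcal G_j)
   =\gamma(Y+Z_j)\prod_{i\geq j}\kappa_i(\gamma),\qquad
 \E(\gamma(Y+Z_j)\mid Y)=\gamma(Y)\prod_{i\geq j}\kappa_i(\gamma).
\]
The martingale \(f_j=\E(f(Y)\mid\mathcal G_j)\) therefore satisfies
\(\E(f_j\mid Y)=(\Psi_jf)(Y)\). Doob's inequality and Burkholder's
square-function inequality \cite{Bu73} bound the maximal and square
functions of \((f_j)\) in \(L^p\). Conditional expectation is a contraction
on \(L^p(\ell^\infty)\) and on \(L^p(\ell^2)\), and the lemma follows.
\end{proof}

For the rest of this section, fix these cutoffs and an admissible
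well-ordering. Write \(\delta_j\) for the symbol of \(\Delta_j\), and call
\(\Omega_j=Q_{j+1}\setminus Q_j\) the \(j\)-th \emph{shell}. The shells
partition \(\Gamma\), and
\begin{equation}\label{eq:shell}
 \delta_j=\varphi_j,\qquad \delta_{j+1}=1-\varphi_j,\qquad
 \delta_i=0\quad(i\ne j,j+1)\qquad\text{on }\Omega_j.
\end{equation}

Condition \eqref{eq:square} allows us to use a different initial
segment at every scale.

\begin{lemma}\label{lem:paste}
For any initial segments \(L_j\), any scalars \(|\varepsilon_j|\leq1\),
every \(1<p<\infty\) and every polynomial \(f\),
\[
 \Bigl\|\sum_j\varepsilon_jP_{L_j}\Delta_jf\Bigr\|_p
 \lesssim A_p\|f\|_p.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:shell}, the sum is finite, and the real function
\(\delta_{j-1}+\delta_j+\delta_{j+1}\) equals one on the support of
\(\delta_j\). For a polynomial \(g\) we thus have
\[
 \Bigl\langle\sum_j\varepsilon_jP_{L_j}\Delta_jf,g\Bigr\rangle
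 =\sum_j\varepsilon_j\bigl\langle P_{L_j}\Delta_jf,
       (\Delta_{j-1}+\Delta_j+\Delta_{j+1})g\bigr\rangle.
\]
The Cauchy--Schwarz and H\"older inequalities, together with
\eqref{eq:square} and \eqref{eq:LP}, show that the modulus of this is
\(\lesssim A_p\|f\|_p\|g\|_{p'}\).
\end{proof}

\subsection{Descent through the well-ordering}

The symbols in Lemma~\ref{lem:paste} usually take values other than
\(0\) and \(1\), and need not be finitely supported. The following choice
of segments removes both defects.

\begin{lemma}\label{lem:descent}
For every \(l\geq0\) there are an integer \(l'>l\), a set \(K\) with
\(Q_l\subseteq K\subseteq Q_{l'}\), and initial segments \(L_j\),
\(l<j<l'\), such that
\[
 P_K=\Phi_l+\sum_{l<j<l'}P_{L_j}\Delta_j.
\]
\end{lemma}

\begin{proof}
Put \(L_l=\Gamma\). For \(j\geq l\), let \(L_{j+1}\) be the smallest initial
segment containing the finite set \(L_j\cap\Omega_j\). Then
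\begin{equation}\label{eq:agree}
 L_{j+1}\subseteq L_j,\qquad L_{j+1}\cap\Omega_j=L_j\cap\Omega_j.
\end{equation}
If \(L_{j+1}\) is nonempty, it has a largest element \(\xi_j\), and
\(\xi_j\in\Omega_j\). Suppose this happens for every \(j\geq l\). The
\(\xi_j\) are distinct, because the shells are disjoint, and they are
nonincreasing by \eqref{eq:agree}. They then form an infinite strictly
decreasing sequence, which is impossible in a well-ordering. So there
is \(l'>l\) with \(L_j=\varnothing\) for all \(j\geq l'\).

The operator on the right in the lemma has the symbol
\[
 m=\varphi_l+\sum_{j>l}1_{L_j}\delta_j.
\]
On \(Q_l\) we have \(m=1\). On a shell \(\Omega_j\) with \(j\geq l\),
\eqref{eq:shell} and \eqref{eq:agree} give
\[
 m=1_{L_j}\varphi_j+1_{L_{j+1}}(1-\varphi_j)=1_{L_j}.
\]
Here we used \(L_l=\Gamma\) when \(j=l\), and \(\varphi_l=0\) on \(\Omega_j\)
when \(j>l\). Hence \(m\) is the indicator function of
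\[
 K=Q_l\cup\bigcup_{l\leq j<l'}(L_j\cap\Omega_j).\qedhere
\]
\end{proof}

\begin{remark}
Suppose \(\Gamma=\Z^2\) and the \(Q_j\), \(j\geq1\), are strictly increasing
centered squares. Order the rows, and the points within each row, in
the pattern \(0,1,-1,2,-2,\ldots\). Then \(K\) consists of pieces of the
rows meeting \(Q_{l+1}\). The last row is cut at the boundary of
\(Q_{l+1}\), the preceding one at the boundary of \(Q_{l+2}\), and so on.
Thus only one row ends at each scale. Opposite rows have different
lengths, which is how \(K\) escapes Proposition~\ref{prop:symmetric}.
\end{remark}

\subsection{Assembling the enumeration}

\begin{proof}[Proof of Theorem~\ref{thm:convert}]
Starting from \(l_0=0\), apply Lemma~\ref{lem:descent} repeatedly. We
obtain integers \(l_0<l_1<\cdots\) and sets \(K_i\) with
\(Q_{l_i}\subseteq K_i\subseteq Q_{l_{i+1}}\) and
\[
 P_{K_i}=\Phi_{l_i}+R_i,\qquad
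 R_i=\sum_{l_i<j<l_{i+1}}P_{L_j}\Delta_j.
\]
The finite sets \(K_i\) increase to \(\Gamma\). Put \(K_{-1}=\varnothing\),
\(l_{-1}=-1\) and \(R_{-1}=0\). Enumerate \(\Gamma\) by listing the blocks
\(K_i\setminus K_{i-1}\), \(i\geq0\), one after another, each in the order
\(\prec\). This enumeration does not depend on \(p\).

Let \(f\) be a polynomial and set
\[
 f_i=P_{K_i\setminus K_{i-1}}f
    =\sum_{l_{i-1}<j\leq l_i}\Delta_jf+R_if-R_{i-1}f.
\]
Only finitely many of the \(f_i\) and \(R_if\) are nonzero. Different
operators \(R_i\) involve disjoint ranges of \(j\). Hence, for all signs
\(\varepsilon_i\), Lemma~\ref{lem:paste} gives
\begin{equation}\label{eq:signs}
 \Bigl\|\sum_i\varepsilon_iR_if\Bigr\|_p+
 \Bigl\|\sum_i\varepsilon_if_i\Bigr\|_p\lesssim A_p\|f\|_p.
\end{equation}
Every partial sum of \(f\) in the new order has the form
\(P_{K_{i-1}}f+P_Lf_i\), where \(L\) is an initial segment for \(\prec\).
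The maximal partial sum is therefore at most
\begin{equation}\label{eq:three}
 \sup_j|\Phi_jf|+\sup_i|R_if|+\sup_i\M f_i.
\end{equation}
If \((v_i)\) is a finite family in a seminormed space and the
\(\varepsilon_i\) are independent random signs, then
\(v_i=\E_\varepsilon(\varepsilon_i\sum_j\varepsilon_jv_j)\), so
\(\max_i\|v_i\|\leq\E_\varepsilon\|\sum_j\varepsilon_jv_j\|\). Applied at
each point, this gives
\[
 \sup_i|R_if|\leq\E_\varepsilon\Bigl|\sum_i\varepsilon_iR_if\Bigr|,
 \qquad
 \sup_i\M f_i\leq\E_\varepsilon\M\Bigl(\sum_i\varepsilon_if_i\Bigr).
\]
By \eqref{eq:LP} and \eqref{eq:signs}, the first two terms of
\eqref{eq:three} have norm \(\lesssim A_p\|f\|_p\). For the third,
\eqref{eq:maximal} and \eqref{eq:signs} already give the bound
\(\lesssim A_p^2\|f\|_p\). To keep the dependence on \(A_p\) explicit, we
record this as the conclusion:
\begin{equation}\label{eq:constant}
 C_p\leq c_pA_p^2,
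\end{equation}
where \(c_p\) depends only on \(p\). The bound \(C_p\lesssim A_p\) in the
statement is to be read in this precise sense, that is, with implicit
constant \(c_pA_p\); in our application \(A_p\) depends only on \(p\).
\end{proof}

\section{Cyclic towers and the lexicographic well-ordering}
\label{sec:towers}

It remains to find an admissible well-ordering whose constants depend
only on \(p\).

\subsection{The tower and its tree of cosets}

As \(\Gamma\) is countable, it is the union of a finite or infinite
strictly increasing chain \(\{1\}=\Gamma_0\subset\Gamma_1\subset\cdots\)
in which \(\Gamma_k\) is generated by \(\Gamma_{k-1}\) and one character
\(\rho_k\). Let \(m_k\leq\infty\) be the order of \(\Gamma_k/\Gamma_{k-1}\).
The \emph{digits} at place \(k\), listed in increasing order, are
\[
 0,1,\ldots,m_k-1\quad\text{if }m_k<\infty,\qquad
 0,1,-1,2,-2,\ldots\quad\text{if }m_k=\infty.
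\]
Each character is uniquely a product \(\prod_k\rho_k^{a_k}\) with digits
\(a_k\), finitely many of them nonzero. Two characters lie in the same
coset of \(\Gamma_k\) exactly when their digits agree beyond place \(k\).
Define \(\prec\) by comparing digits at the highest place where they
differ. Each \(\Gamma_k\) is an initial segment and is a lexicographic
product of finitely many well-ordered sets. Thus \(\prec\) is a
well-ordering.

The spectrum of a polynomial lies in some \(\Gamma_n\). We fix \(n\) in
this section and the next; no constant will depend on it. A
\emph{node of level} \(k\), \(0\leq k\leq n\), is a coset \(\omega\) of
\(\Gamma_k\) in \(\Gamma_n\), and we write \(|\omega|=k\). Under inclusion
the nodes form a countable tree of finite height, with root
\(\Gamma_n\) and with the singletons as leaves. The letter \(c\) always
denotes a node other than the root, and \(c^+\) is its parent.

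The children of a node are ordered by their digits. Let \(T_c\) be the
Fourier projection onto the union of the finitely many children of
\(c^+\) that precede \(c\). For \(\xi\in\Gamma_n\) we have Paley's
decomposition
\begin{equation}\label{eq:paley}
 S_\xi:=P_{\{\gamma:\,\gamma\prec\xi\}}=\sum_{c\ni\xi}T_c.
\end{equation}
If \(f\) has spectrum in \(\Gamma_n\) and \(L\) is an initial segment, then
\(P_Lf\) equals \(f\) or one of the functions \(S_\xi f\).

From now on, \(\E\) denotes integration over \(G\). Let \(\F_k\) be the
\(\sigma\)-algebra generated by \(\Gamma_k\). The conditional expectation
\(\E_k=P_{\Gamma_k}\) averages over the cosets of the annihilator \(G_k\)
of \(\Gamma_k\). If \(|\omega|=k\) and \(\xi\in\omega\), then
\begin{equation}\label{eq:coset}
 P_\omega u(x)=\xi(x)\,\E_k(\overline\xi u)(x)
   =\int_{G_k}u(x+y)\overline{\xi(y)}\,dy.
\end{equation}
So \(|P_\omega u|\) is \(\F_k\)-measurable and at most \(\E_k|u|\), and
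\(P_\omega\) commutes with multiplication by bounded \(\F_k\)-measurable
functions. In particular, \(T_c\) commutes with multiplication by
bounded \(\F_{|c|}\)-measurable functions. Distinct nodes of level \(k\)
give distinct characters of \(G_k\), so the Hausdorff--Young inequality
on \(G_k\) yields
\begin{equation}\label{eq:HY}
 \Bigl(\sum_{|\omega|=k}|P_\omega u|^{s'}\Bigr)^{s/s'}\leq\E_k|u|^s
 \qquad(1<s\leq2).
\end{equation}

\subsection{The classical inputs}

The first input is the vector-valued Carleson--Hunt theorem. For
\(1<p,q<\infty\) and functions \(U_i\) on the circle,
\begin{equation}\label{eq:CH}
 \Bigl\|\Bigl(\sum_i\sup_I|P_IU_i|^q\Bigr)^{1/q}\Bigr\|_{L^p(\T)}
 \lesssim\Bigl\|\Bigl(\sum_i|U_i|^q\Bigr)^{1/q}\Bigr\|_{L^p(\T)},
\end{equation}
where \(I\) runs over the finite intervals of \(\Z\). See \cite{RRT86}; it
also follows by extrapolation from the weighted inequality of Hunt and
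Young \cite{HY74}. Arbitrary intervals reduce to symmetric ones by the
\(\ell^q\)-valued Riesz projection.

The second is the Burkholder--Rosenthal inequality \cite{Bu73,P94}. If
\(r\geq2\) and \((d_k)_{l<k\leq n}\) are martingale differences with values
in a Hilbert space, then
\begin{equation}\label{eq:BR}
 \E_l\max_m\Bigl|\sum_{l<k\leq m}d_k\Bigr|^r\asymp
 \E_l\Bigl(\sum_{k>l}\E_{k-1}|d_k|^2\Bigr)^{r/2}
 +\E_l\sum_{k>l}|d_k|^r.
\end{equation}
The conditional form follows from the usual one by restriction to sets
in \(\F_l\).

The third is the energy inequality \cite{Ga73}. If \(w_k\geq0\) is
\(\F_{k-1}\)-measurable and \(\E_l\sum_{k>l}w_k\leq a\) for every \(l\), then
\begin{equation}\label{eq:energy}
 \E_l\Bigl(\sum_{k>l}w_k\Bigr)^j\leq j!\,a^j\qquad(j=1,2,\ldots).
\end{equation}
To see this, bound the power by
\(j!\sum_{k_1\leq\cdots\leq k_j}w_{k_1}\cdots w_{k_j}\) and sum out the
indices from the last to the first.

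\subsection{One step of the tower}

For a node \(\omega\) of positive level, put
\[
 \C_\omega u=\sup_{c:\,c^+=\omega}|T_cu|.
\]
This function is \(\F_{|\omega|}\)-measurable. The operator \(\C_\omega\) is
a Carleson operator for a cyclic group of frequencies, and its bounds
do not depend on the order of that group.

\begin{lemma}\label{lem:step}
Let \(1<p,q<\infty\) and \(k\geq1\). Let \((\omega_i)\) be a countable family
of nodes of level \(k\), with repetitions allowed, and let \(u_i\in L^2\)
have spectrum in \(\omega_i\). Then
\[
 \E_{k-1}\Bigl(\sum_i(\C_{\omega_i}u_i)^q\Bigr)^{p/q}
 \lesssim\E_{k-1}\Bigl(\sum_i|u_i|^q\Bigr)^{p/q}.
\]
\end{lemma}

\begin{proof}
Let \(\xi_i\) be the element of \(\omega_i\) whose first \(k\) digits vanish.
The children of \(\omega_i\) are \(c_{i,a}=\xi_i\rho_k^a\Gamma_{k-1}\), where
\(a\) is a digit. For almost every \(x\), we have in \(L^2(G_{k-1})\), as
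functions of \(y\),
\[
 \overline{\xi_i(y)}\,u_i(x+y)=\sum_aP_{c_{i,a}}u_i(x)\,\rho_k(y)^a.
\]
Replacing \(u_i\) by \(T_cu_i\) restricts \(a\) to an interval. The character
\(\rho_k\) has order \(m_k\) on \(G_{k-1}\), so \(\rho_k(y)\) is uniformly
distributed on the circle or on the \(m_k\)-th roots of unity. If
\(m_k=\infty\), the assertion is therefore \eqref{eq:CH}.

If \(m=m_k<\infty\), we need \eqref{eq:CH} on \(\Z/m\Z\), for intervals in
\([0,m)\). Fix a smooth compactly supported function \(\psi\) equal to one
on \([-1,1]\), and put \(V(\theta)=\sum_a\psi(a/m)e^{2\pi ia\theta}\).
Poisson summation gives
\(|V(\theta)|\lesssim m(1+m\operatorname{dist}(\theta,\Z))^{-2}\). By
Schur's test, for every Banach space \(X\), the maps
\[
 v\longmapsto\frac1m\sum_{t=0}^{m-1}v(t)V(\,\cdot-t/m),\qquad
 U\longmapsto\bigl((U*V)(t/m)\bigr)_{t=0}^{m-1}
\]
act from \(L^p(\Z/m\Z;X)\) to \(L^p(\T;X)\) and in the opposite direction,
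respectively, with absolute bounds. The first preserves the Fourier
coefficients in \([0,m)\). The second samples polynomials with spectrum
in \([0,m)\) exactly. Apply the first with \(X=\ell^q\), then
\eqref{eq:CH}, and then the second, with \(X=\ell^q(\ell^\infty)\), to the
family of partial sums.
\end{proof}

Combining the steps along fixed chains gives the first admissibility
condition. The argument is a Hilbert-valued form of the martingale
proof of norm convergence for Vilenkin series; compare \cite{Sc76,W94}.

\begin{proposition}\label{prop:square}
The lexicographic well-ordering satisfies \eqref{eq:square} with a
constant depending only on \(p\).
\end{proposition}

\begin{proof}
By duality we may assume \(p\geq2\). We may also assume that the \(f_i\)
have spectrum in \(\Gamma_n\) and, after separating the terms left
unchanged, that \(P_{L_i}=S_{\xi_i}\). For \(1\leq k\leq n\), put
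\(c_{i,k}=\xi_i\Gamma_{k-1}\) and
\[
 d_{k,i}=(\E_k-\E_{k-1})(\overline{\xi_i}f_i),\qquad
 d'_{k,i}=\overline{\xi_i}\,T_{c_{i,k}}f_i
         =\overline{\xi_i}\,T_{c_{i,k}}(\xi_id_{k,i}).
\]
Both functions have spectrum in \(\Gamma_k\setminus\Gamma_{k-1}\). So
\(d_k=(d_{k,i})_i\) and \(d'_k=(d'_{k,i})_i\) are \(\ell^2\)-valued martingale
differences. Lemma~\ref{lem:step} gives
\(\E_{k-1}|d'_k|^t\lesssim\E_{k-1}|d_k|^t\) for \(t=2\) and \(t=p\). Using
both directions of \eqref{eq:BR} and then Doob's inequality, we get
\[
 \Bigl\|\sum_kd'_k\Bigr\|_p
 \lesssim\Bigl\|\max_m\Bigl|\sum_{k\leq m}d_k\Bigr|\Bigr\|_p
 \lesssim\Bigl\|\Bigl(\sum_i|f_i|^2\Bigr)^{1/2}\Bigr\|_p.
\]
By \eqref{eq:paley}, \(\sum_kd'_{k,i}=\overline{\xi_i}S_{\xi_i}f_i\).
\end{proof}

\section{The maximal inequality for the lexicographic order}
\label{sec:maximal}

We now verify the second admissibility condition.

\begin{proposition}\label{prop:maximal}
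The lexicographic well-ordering satisfies \eqref{eq:maximal} with a
constant depending only on \(p\).
\end{proposition}

For bounded \((m_k)\), with a constant depending on the bound, this is
the setting of Gosselin's theorem \cite{G73}. We need arbitrary cyclic
quotients, including infinite ones, and give a complete proof. As in
the classical arguments \cite{C66,B67,S69,G73}, we sort local Fourier
coefficients by size and count the large ones by Bessel's inequality.
The viewpoint is that of Schipp's tree martingales; see \cite{W94}.
When \(m_k\) is large, however, \(T_c\) spreads a function that lives on a
small set to points where no large coefficient is seen. We control
this effect by chaining with a variable truncation level, an idea
taken from the theory of empirical processes \cite{Os87}.

\subsection{Martingale differences on the tree}

Call \((D_c)\) a \emph{difference family} if each \(D_c\in L^2\) has
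spectrum in \(c^+\setminus c\). For each \(\xi\in\Gamma_n\), the functions
\(\overline\xi D_{\xi\Gamma_{k-1}}\), \(1\leq k\leq n\), are then martingale
differences for \((\F_k)\). Put
\[
 D^*=\sup_{\xi\in\Gamma_n}\Bigl|\sum_{c\ni\xi}D_c\Bigr|,\qquad
 Y_\nu(D)=\max_m\Bigl|\sum_{c\supseteq\nu,\ |c|<m}D_c\Bigr|.
\]
The nodes above a given node \(\nu\) form a single chain, so
\eqref{eq:BR} applies to \(Y_\nu(D)\) with \(l=|\nu|\).

An \emph{upper set} is a set of nodes \(\R=\R(x)\), depending on
\(x\in G\), such that \(c\in\R\) implies \(c^+\in\R\) and
\(\{\omega\in\R\}\in\F_{|\omega|}\) for every \(\omega\). Let \(N_\R(x)\) be
the number of its minimal nodes. These nodes are pairwise disjoint.
Within an upper set, only the chains starting from them matter.

\begin{lemma}\label{lem:cover}
Let \((D_c)\) be a difference family, let \(r\geq1\), and suppose that
\(\E_{|\nu|}Y_\nu(D)^r\leq b^r\) for every node \(\nu\), where \(b\) is a
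constant. Then, for every upper set \(\R\),
\[
 \E\sup_\xi\Bigl|\sum_{c\ni\xi}1_{\{c\in\R\}}D_c\Bigr|^r
 \leq(2b)^r\,\E N_\R.
\]
\end{lemma}

\begin{proof}
Fix \(x\) and \(\xi\). If some node of \(\R\) contains \(\xi\), the lowest such
node contains a minimal node \(\nu\) of \(\R\). The sum then runs over a
final part of the chain above \(\nu\), so its modulus is at most
\(2Y_\nu(D)\). The \(r\)-th power of the supremum is thus at most
\[
 2^r\sum_\nu1_{\{\nu\text{ is minimal in }\R\}}Y_\nu(D)^r.
\]
The event in this sum belongs to \(\F_{|\nu|}\). Condition each term on
\(\F_{|\nu|}\) and integrate.
\end{proof}

For the next two statements, let \(u_c\in L^2\) have spectrum in \(c^+\),
and put
\begin{equation}\label{eq:center}
 D_c=u_c-P_cu_c.
\end{equation}
For each node \(\omega\) of positive level, let \(B_\omega\) be an
\(\F_{|\omega|}\)-measurable function such that \(|u_c|\leq B_\omega\) for
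all children \(c\) of \(\omega\). Write \(\E^-_\omega=\E_{|\omega|-1}\), and
define
\begin{equation}\label{eq:V}
 V_\omega=\sum_{\nu\subseteq\omega,\ |\nu|\geq1}\E^-_\nu B_\nu^2,
 \qquad H=\E V_{\Gamma_n}=\sum_\omega\E B_\omega^2.
\end{equation}
The function \(V_\omega\) vanishes for leaves, is
\(\F_{|\omega|-1}\)-measurable otherwise, and increases with \(\omega\).
By considering the highest node that contributes, we see that
\begin{equation}\label{eq:chain}
 \sum_{\omega\ni\xi,\ |\omega|\geq1}
   1_{\{V_\omega\leq t^2\}}\E^-_\omega B_\omega^2\leq t^2
 \qquad(\xi\in\Gamma_n,\ t>0).
\end{equation}
The following estimate treats all chains at once, with no loss
depending on the height or the branching of the tree.

\begin{lemma}\label{lem:tree}
For \(r>2\) and \(\sigma,y>0\),
\[
 \mu\Bigl\{\sup_\xi\Bigl|\sum_{c\ni\xi}
       1_{\{V_{c^+}\leq\sigma^2\}}D_c\Bigr|>y\Bigr\}
 \lesssim\frac{\sigma^{r-2}H}{y^r}
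   +\frac1y\sum_\omega\E\bigl(B_\omega1_{\{B_\omega>\sigma\}}\bigr).
\]
\end{lemma}

\begin{proof}
We may assume \(H<\infty\). For \(\omega=c^+\) and \(A\in\F_{|\omega|}\), put
\[
 D_c[A]=1_Au_c-P_c(1_Au_c).
\]
This function has spectrum in \(\omega\setminus c\) and is countably
additive in \(A\). Moreover \(D_c[A\cap A']=1_{A'}D_c[A]\) for
\(A'\in\F_{|c|}\). By \eqref{eq:coset},
\begin{equation}\label{eq:pieces}
 |D_c[A]|\leq1_AB_\omega+\E^-_\omega(1_AB_\omega),\qquad
 \E^-_\omega|D_c[A]|^2\leq\E^-_\omega(1_AB_\omega^2).
\end{equation}
The summands in the lemma are \(D_c[V_\omega\leq\sigma^2]\). Put
\(t_j=2^{-j}\sigma\) for \(j\geq0\). Apart from a set where \(B_\omega=0\),
the event \(\{V_\omega\leq\sigma^2\}\) is the disjoint union of the events
\begin{align*}
 A_\omega&=\{V_\omega\leq\sigma^2,\ B_\omega>\sigma\},\\
 I_{\omega,j}&=\{t_{j+1}^2<V_\omega\leq t_j^2,\ B_\omega^2\leq V_\omega\},\\
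 J_{\omega,j}&=\{t_{j+1}<B_\omega\leq t_j,\ B_\omega^2>V_\omega\}.
\end{align*}
By \eqref{eq:pieces}, the maximal function of the family
\(D_c[A_{c^+}]\) has integral at most
\(2\sum_\omega\E(B_\omega1_{\{B_\omega>\sigma\}})\). We claim that for each
\(j\) the maximal functions of the families \(D_c[I_{c^+,j}]\) and
\(D_c[J_{c^+,j}]\) have \(r\)-th moment \(\lesssim t_j^{r-2}H\). Since
\(r>2\), their \(L^r\) norms then sum to
\(\lesssim\sigma^{1-2/r}H^{1/r}\), and Chebyshev's inequality proves the
lemma.

\emph{The events \(I_{\omega,j}\).}
Put \(D'_c=D_c[B_\omega^2\leq V_\omega\leq t_j^2]\), where \(\omega=c^+\).
By \eqref{eq:pieces} and \eqref{eq:chain}, we have \(|D'_c|\leq2t_j\), and
the conditional variances along any chain sum to at most \(t_j^2\).
Thus \eqref{eq:BR} gives \(\E_{|\nu|}Y_\nu(D')^r\lesssim t_j^r\) for all
\(\nu\). The upper set \(\R=\{\omega:V_\omega>t_{j+1}^2\}\) has
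\(N_\R\leq V_{\Gamma_n}/t_{j+1}^2\), since its minimal nodes are disjoint.
Hence \(\E N_\R\leq4H/t_j^2\). Now
\[
 D_c[I_{c^+,j}]=1_{\{c^+\in\R\}}D'_c
 =1_{\{c\in\R\}}D'_c+1_{\{c\notin\R,\ c^+\in\R\}}D'_c.
\]
Lemma~\ref{lem:cover} gives the claimed bound for the first term. The
second is nonzero at most once on each chain, and has modulus at most
\(2t_j1_{\{N_\R\geq1\}}\). It therefore satisfies the same bound.

\emph{The events \(J_{\omega,j}\).}
Write \(J_\omega=J_{\omega,j}\) and \(\pi_\omega=\E^-_\omega1_{J_\omega}\).
Then \(|D_c[J_\omega]|\leq t_j(1_{J_\omega}+\pi_\omega)\) and
\[
 \pi_\omega\leq4t_j^{-2}1_{\{V_\omega\leq t_j^2\}}\E^-_\omega B_\omega^2.
\]
By \eqref{eq:chain}, the \(\pi_\omega\) sum to at most \(4\) along any
chain. Also \(\sum_\omega\E\pi_\omega=\sum_\omega\mu(J_\omega)\leq4H/t_j^2\).
It follows that
\[
 \E\sup_\xi\Bigl(\sum_{\omega\ni\xi}\pi_\omega\Bigr)^r
 \leq4^{r-1}\sum_\omega\E\pi_\omega\lesssim H/t_j^2.
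\]
Next, \eqref{eq:BR} applied to the differences
\(1_{J_\omega}-\pi_\omega\) along the chain above \(\nu\) gives
\(\E_{|\nu|}(1+\sum_{\omega\supsetneq\nu}1_{J_\omega})^r\lesssim1\).
Considering on each chain the lowest node \(\nu\) for which \(J_\nu\)
occurs, we obtain
\[
 \E\sup_\xi\Bigl(\sum_{\omega\ni\xi}1_{J_\omega}\Bigr)^r
 \leq\sum_\nu\E\Bigl[1_{J_\nu}
      \Bigl(1+\sum_{\omega\supsetneq\nu}1_{J_\omega}\Bigr)^r\Bigr]
 \lesssim H/t_j^2.
\]
Multiplying the last two estimates by \(t_j^r\) proves the claim.
\end{proof}

For exponents below two we need a version that matches the
Hausdorff--Young inequality \eqref{eq:HY}.

\begin{corollary}\label{cor:tree}
For \(1<s\leq2\), the family \eqref{eq:center} satisfies
\[
 \mu\{D^*>1\}\lesssim\sum_{k=1}^n\E W_k,\qquad
 W_k=\Bigl(\sum_{|\omega|=k}B_\omega^{s'}\Bigr)^{s/s'}.
\]
\end{corollary}

\begin{proof}
For \(\omega=c^+\) of level \(k\), write
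\(D_c=D_c[B_\omega\leq W_k]+D_c[B_\omega>W_k]\). A chain has one node at
each level. So by \eqref{eq:pieces} the first family has maximal
function at most \(\sum_k(W_k+\E_{k-1}W_k)\), and Markov's inequality
applies. The second family is of the form \eqref{eq:center}, with
majorants \(\widetilde B_\omega=B_\omega1_{\{B_\omega>W_k\}}\). Since
\(s'\geq2\) and \(s'/s=s'-1\),
\[
 \sum_{|\omega|=k}\widetilde B_\omega^2
 \leq W_k^{2-s'}\sum_{|\omega|=k}B_\omega^{s'}=W_k
\]
where \(0<W_k<\infty\), and the resulting bound is trivial elsewhere.
The corresponding quantities \eqref{eq:V} thus satisfy
\(\widetilde H\leq\sum_k\E W_k\). Outside a set of measure at most
\(\widetilde H\), all the \(\widetilde V_\omega\) are at most one. Now use
Lemma~\ref{lem:tree} with \(r=4\), \(\sigma=1\) and \(y=1/2\), noting that
\(\widetilde B_\omega1_{\{\widetilde B_\omega>1\}}\leq\widetilde B_\omega^2\).
\end{proof}

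\subsection{Local coefficients of a fixed size}

Fix \(1<p<\infty\) and a bounded \(\F_n\)-measurable function \(f\). Put
\(q=\max(p,p')\), \(r=4q+4\), and
\[
 \tau=\min\{k\in\{0,\ldots,n\}:\E_k|f|^p>1\},\qquad\min\varnothing=\infty.
\]
For each node define
\[
 h_\omega=1_{\{\tau>|\omega|\}}P_\omega f,\qquad
 a_\omega=\sup_{\nu\subseteq\omega}|h_\nu|.
\]
The function \(a_\omega\) is \(\F_{|\omega|}\)-measurable, increases with
\(\omega\), and is at most one. Therefore
\begin{equation}\label{eq:levels}
 h_\omega=\sum_{\lambda\in\{1/2,1/4,\ldots\}}g^\lambda_\omega,\qquad
 g^\lambda_\omega=1_{\{\lambda<a_\omega\leq2\lambda\}}h_\omega.
\end{equation}
Each \(g^\lambda_\omega\) has spectrum in \(\omega\) and modulus at most
\(2\lambda\). In this subsection we fix \(\lambda\), write
\(g_\omega=g_\omega^\lambda\), and study the difference family
\[
 D^\lambda_c=T_cg_{c^+}.
\]
Let \(\R_0\) be the upper set \(\{\omega:a_\omega>\lambda\}\), let
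\(N=N_{\R_0}\), and let \(\beta_\omega\in\F_{|\omega|}\) be the event that
\(\omega\) is minimal in \(\R_0\). We begin by counting these nodes.

\begin{lemma}\label{lem:count}
We have \(\E N\lesssim\lambda^{-q}\|f\|_p^p\).
\end{lemma}

\begin{proof}
The operators \(1_{\beta_\omega}P_\omega\) are orthogonal projections, and
their ranges are mutually orthogonal. Indeed, disjoint nodes give
disjoint spectra, while distinct nested nodes give disjoint events.
Let \(f_1\) equal \(f\) where \(\lambda/4<|f|\leq(4/\lambda)^{1/(p-1)}\), and
zero elsewhere. On \(\{\tau>k\}\),
\[
 \E_k|f-f_1|\leq\frac\lambda4+\frac\lambda4\E_k|f|^p\leq\frac\lambda2.
\]
On \(\beta_\omega\) we have \(|h_\omega|>\lambda\), hence \(\tau>|\omega|\) and
\(|P_\omega f_1|>\lambda/2\). Bessel's inequality gives
\(\E N\leq4\lambda^{-2}\|f_1\|_2^2\). Finally, \(\|f_1\|_2^2\) is at most
\((\lambda/4)^{2-p}\|f\|_p^p\) if \(p\geq2\), and at most
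\((4/\lambda)^{(2-p)/(p-1)}\|f\|_p^p\) if \(p<2\). In both cases the
resulting power of \(\lambda\) is \(-q\).
\end{proof}

Along a single chain we gain a positive power of \(\lambda\). In the
high moment \(r\), this outweighs the loss in the count.

\begin{lemma}\label{lem:path}
For every node \(\nu\),
\[
 \E_{|\nu|}Y_\nu(D^\lambda)^r+
 \E_{|\nu|}\max_{\omega\supsetneq\nu}(\C_\omega g_\omega)^r
 \lesssim\lambda^{r/2}.
\]
\end{lemma}

\begin{proof}
Choose \(\xi\in\nu\), and put \(\omega_k=\xi\Gamma_k\) and
\(z_k=\E_k(\overline\xi f)\). Then
\[
 \overline\xi g_{\omega_k}=1_{A_k}z_k,\qquad
 A_k=\{\tau>k,\ \lambda<a_{\omega_k}\leq2\lambda\},
\]
and \(|z_k|\leq2\lambda\) on \(A_k\). At each point, the indices \(k\) for
which \(A_k\) occurs form an interval. Thus the differences
\(e_k=g_{\omega_k}-g_{\omega_{k-1}}\) satisfy, for every \(l\),
\begin{equation}\label{eq:inout}
 \sum_{k>l}|e_k|^2\leq8\lambda^2+
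   \sum_{k>l}1_{A_k\cap A_{k-1}}|z_k-z_{k-1}|^2.
\end{equation}
The function \(\Theta(z)=(\lambda^2+|z|^2)^{1/2}\) is convex on
\(\mathbb C=\mathbb R^2\). On the disc \(|z|\leq2\lambda\), the eigenvalues
of its Hessian are at least \(5^{-3/2}\lambda^{-1}\). Hence
\[
 1_{A_k\cap A_{k-1}}|z_k-z_{k-1}|^2\leq23\lambda
 \bigl(\Theta(z_k)-\Theta(z_{k-1})
       -\nabla\Theta(z_{k-1})\cdot(z_k-z_{k-1})\bigr).
\]
The gradient term has conditional mean zero, and
\(\lambda\leq\Theta(z)\leq\lambda+|z|\). The last sum in \eqref{eq:inout}
therefore has \(\F_l\)-conditional expectation at most
\(23\lambda\,\E_l|f|\). On \(\{\tau>l\}\) we have \(\E_l|f|\leq1\), and on
\(\{\tau\leq l\}\) all \(e_k\) with \(k>l\) vanish. Consequently
\[
 \E_l\sum_{k>l}|e_k|^2\leq27\lambda\qquad\text{for every }l.
\]
By \eqref{eq:energy}, Jensen's inequality, and the bound
\(|e_k|\leq4\lambda\), it follows that
\begin{equation}\label{eq:emoments}
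 \E_l\Bigl(\sum_{k>l}\E_{k-1}|e_k|^2\Bigr)^{r/2}
 +\E_l\sum_{k>l}|e_k|^r\lesssim\lambda^{r/2}.
\end{equation}

For a child \(c\) of \(\omega_k\), the function \(T_cg_{\omega_{k-1}}\) is
either \(0\) or \(g_{\omega_{k-1}}\), and it is \(0\) when \(c=\omega_{k-1}\).
Thus
\[
 |D^\lambda_{\omega_{k-1}}|\leq\C_{\omega_k}e_k,\qquad
 \C_{\omega_k}g_{\omega_k}\leq\C_{\omega_k}e_k+2\lambda.
\]
Lemma~\ref{lem:step} gives
\(\E_{k-1}(\C_{\omega_k}e_k)^t\lesssim\E_{k-1}|e_k|^t\) for \(t=2\) and
\(t=r\). Take \(l=|\nu|\). The bound for \(Y_\nu(D^\lambda)\) now follows from
\eqref{eq:BR} and \eqref{eq:emoments}. For the other term, bound
\(\max_{k>l}(\C_{\omega_k}e_k)^r\) by the sum over \(k>l\) and use
\eqref{eq:emoments} again.
\end{proof}

We combine these estimates by cutting each chain where it enters a
suitable enlargement of \(\R_0\).

\begin{lemma}\label{lem:level}
We have \(\mu\{(D^\lambda)^*>3\lambda^{1/4}\}\lesssim\lambda\|f\|_p^p\).
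\end{lemma}

\begin{proof}
For nodes \(\omega\) of positive level, put
\(b_\omega=1_{\beta_\omega}g_\omega\) and \(B_\omega=\C_\omega b_\omega\), and
let \(u_c=T_cb_{c^+}\). Then \(P_cu_c=0\) and \(|u_c|\leq B_{c^+}\). Define
\(V_\omega\) and \(H\) by \eqref{eq:V}. By Lemma~\ref{lem:step},
\begin{equation}\label{eq:B}
 H\lesssim\lambda^2\,\E N,\qquad
 \sum_\omega\E B_\omega^r\lesssim\lambda^r\,\E N.
\end{equation}
Consider the upper set \(\R=\R_0\cup\{\omega:V_\omega>\lambda\}\). A
minimal node of \(\R\) either is minimal in \(\R_0\) or has
\(V_\omega>\lambda\). Hence
\[
 \E N_\R\leq\E N+H/\lambda\lesssim\E N.
\]

Let \(U_\omega\in\F_{|\omega|-1}\) be the event that no child of \(\omega\)
belongs to \(\R_0\). Then \(b_\omega=1_{U_\omega}g_\omega\), so
\(u_c=1_{U_{c^+}}D^\lambda_c\) and
\(B_\omega=1_{U_\omega}\C_\omega g_\omega\). The event
\(U_{c^+}\cap\{V_{c^+}\leq\lambda\}\) occurs whenever \(c^+\notin\R\), and
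never when \(c\in\R\). It follows that
\[
 D^\lambda_c=1_{\{V_{c^+}\leq\lambda\}}u_c+1_{\{c\in\R\}}D^\lambda_c
\]
unless \(c\notin\R\) and \(c^+\in\R\). This exception arises at most once on
each chain, and the error is then at most \(\C_{c^+}g_{c^+}\). Therefore
\begin{equation}\label{eq:cut}
 (D^\lambda)^*\leq
 \sup_\xi\Bigl|\sum_{c\ni\xi}1_{\{V_{c^+}\leq\lambda\}}u_c\Bigr|
 +\sup_\xi\Bigl|\sum_{c\ni\xi}1_{\{c\in\R\}}D^\lambda_c\Bigr|
 +\sup_\omega\C_\omega g_\omega.
\end{equation}

Apply Lemma~\ref{lem:tree} with \(\sigma=\lambda^{1/2}\) and
\(y=\lambda^{1/4}\), using \eqref{eq:B} and
\(B_\omega1_{\{B_\omega>\sigma\}}\leq\sigma^{1-r}B_\omega^r\). The first
term in \eqref{eq:cut} exceeds \(\lambda^{1/4}\) on a set of measure
\[
 \lesssim(\lambda^{r/4+1}+\lambda^{r/2+1/4})\,\E N
 \lesssim\lambda^{r/4}\,\E N.
\]
By Lemmas~\ref{lem:cover} and~\ref{lem:path}, the second term has
\(r\)-th moment \(\lesssim\lambda^{r/2}\E N\). For the third, observe that
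outside \(U_\omega\) the node \(\omega\) strictly contains a minimal node of
\(\R_0\). Thus
\[
 \sup_\omega(\C_\omega g_\omega)^r\leq\sum_\omega B_\omega^r+
 \sum_\nu1_{\beta_\nu}\max_{\omega\supsetneq\nu}(\C_\omega g_\omega)^r,
\]
whose integral is \(\lesssim\lambda^{r/2}\E N\) by \eqref{eq:B} and
Lemma~\ref{lem:path}. Chebyshev's inequality now gives
\[
 \mu\{(D^\lambda)^*>3\lambda^{1/4}\}\lesssim\lambda^{r/4}\,\E N.
\]
Since \(r/4=q+1\), Lemma~\ref{lem:count} completes the proof.
\end{proof}

\subsection{The weak-type estimate}

\begin{proof}[Proof of Proposition~\ref{prop:maximal}]
Keep \(p\), \(f\) and \(\tau\) as above. Doob's inequality gives
\(\mu\{\tau<\infty\}\leq\|f\|_p^p\). For \(\omega=c^+\) of level \(k\), write
\[
 T_cf=T_ch_\omega+v_c+1_{\{\tau<k\}}T_cf,\qquad
 v_c=T_c(1_{\{\tau=k\}}P_\omega f).
\]
Here we used \(T_c=T_cP_\omega\) and \(\{\tau<k\}\in\F_{k-1}\). The series
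\eqref{eq:levels} converges uniformly, and each \(T_c\) is bounded on
\(L^\infty\), being a finite sum of operators \eqref{eq:coset}. So
\eqref{eq:paley} gives
\begin{equation}\label{eq:final}
 \sup_\xi|S_\xi f|\leq v^*+\sum_\lambda(D^\lambda)^*
 \qquad\text{on }\{\tau=\infty\}.
\end{equation}

To estimate \(v^*\), note that \(P_cv_c=0\), and apply
Corollary~\ref{cor:tree} with \(s=\min(p,2)\) and
\(B_\omega=\C_\omega(1_{\{\tau=|\omega|\}}P_\omega f)\). By
Lemma~\ref{lem:step}, with exponents \(s\) and \(s'\), and by \eqref{eq:HY},
\[
 \E W_k\lesssim\E\bigl(1_{\{\tau=k\}}\E_k|f|^s\bigr)
 \leq\E\bigl(1_{\{\tau=k\}}|f|^p\bigr).
\]
The last step holds because
\(\E_k|f|^s\leq(\E_k|f|^p)^{s/p}\leq\E_k|f|^p\) on \(\{\tau=k\}\). Summing
over \(k\) shows that \(\mu\{v^*>1\}\lesssim\|f\|_p^p\).

Let \(c_0=1+3\sum_{j\geq1}2^{-j/4}\). From \eqref{eq:final} and
Lemma~\ref{lem:level} we conclude that
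\[
 \mu\Bigl\{\sup_\xi|S_\xi f|>c_0\Bigr\}\lesssim\|f\|_p^p.
\]
By homogeneity, the sublinear operator \(f\mapsto\sup_\xi|S_\xi f|\) is of
weak type \((p,p)\) on bounded \(\F_n\)-measurable functions. This holds
for every \(1<p<\infty\), so the Marcinkiewicz interpolation theorem gives
the strong type, with a constant depending only on \(p\). Finally,
\(\M f\leq|f|+\sup_\xi|S_\xi f|\) for polynomials with spectrum in
\(\Gamma_n\), and \(n\) was arbitrary.
\end{proof}

\section{Convergence and consequences}\label{sec:end}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:square} and~\ref{prop:maximal}, the
lexicographic well-ordering is admissible, with constants \(A_p\)
depending only on \(p\). Theorem~\ref{thm:convert} gives an enumeration
satisfying \eqref{eq:main} for polynomials, and by \eqref{eq:constant}
the constant \(C_p\) depends only on \(p\). Polynomials are dense in
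\(L^p(G)\), and a maximum of finitely many partial sums depends
continuously on \(f\). Monotone convergence therefore extends
\eqref{eq:main} to all of \(L^p(G)\).

For a polynomial \(g\), the partial sums eventually equal \(g\). Hence
\[
 \limsup_{M\to\infty}\Bigl\|\sup_{N\geq M}
   \Bigl|f-\sum_{n\leq N}\widehat f(\gamma_n)\gamma_n\Bigr|\Bigr\|_p
 \leq(1+C_p)\|f-g\|_p.
\]
The right side can be made arbitrarily small, which proves convergence
both in norm and almost everywhere. The coefficients of a
norm-convergent expansion are unique by orthogonality, so
\((\gamma_n)\) is a Schauder basis.
\end{proof}

\subsection{Arbitrary groups and sets of characters}

Metrizability was needed only to make the dual countable. For a set
\(\Lambda\) of characters, let \(L^p_\Lambda(G)\) be the space of \(L^p\)
functions with spectrum in \(\Lambda\).

\begin{corollary}\label{cor:subset}
Let \(G\) be any compact Hausdorff abelian group, and let \(\Lambda\) be a
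finite or countable set of its characters. Then \(\Lambda\) has an
enumeration for which \eqref{eq:main} holds, with the same constants,
for all \(1<p<\infty\) and all \(f\in L^p_\Lambda(G)\). In this order
\(\Lambda\) is a Schauder basis of \(L^p_\Lambda(G)\), and the expansions
converge almost everywhere.
\end{corollary}

\begin{proof}
Let \(\Gamma'\) be the subgroup of the dual of \(G\times\T\) generated by
\(\Lambda\) and the characters of \(\T\). It is countably infinite, and it
is the dual of the metrizable quotient
\(G'=(G\times\T)/(\Gamma')^\perp\). Apply Theorem~\ref{thm:main} to \(G'\)
and restrict the enumeration to \(\Lambda\). Polynomials with spectrum in
\(\Lambda\) factor through \(G'\), and the quotient map preserves Haar
measure, so \eqref{eq:main} holds for them. They are dense in
\(L^p_\Lambda(G)\), as one sees by convolving with a polynomial
approximate identity. The preceding proof now applies.
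\end{proof}

For \(p=2\), the finite case of the corollary is Garsia's conjecture for
systems of characters. The countable case answers Kolmogorov's
rearrangement problem for these systems in the affirmative. The
counterexamples of \cite{L26} are built from two differently ordered
copies of a character system; by the corollary, one copy can never
suffice.

Every integrable function has countable spectrum. So on any compact
abelian group, the Fourier series of a function in \(L^p\),
\(1<p<\infty\), converges in norm and almost everywhere in an order that
depends only on its spectrum. This applies in particular to the
continuous functions of \cite{N26}, whose series diverge almost
everywhere when ordered by the size of the coefficients.

\begin{remark}
The range of exponents in \eqref{eq:main} cannot be enlarged. At
\(p=1\) or \(p=\infty\) the inequality would make the Lebesgue functions
uniformly bounded, and Olevskii showed that this is impossible for a
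uniformly bounded orthonormal sequence \cite[Chapter~I]{O75}. We have
not determined the optimal growth of \(C_p\) as \(p\to1\) or
\(p\to\infty\).
\end{remark}

\end{document}
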